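\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\bh}{\mathcal{B}(\mathcal{H})}
\newcommand{\eps}{\varepsilon}
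\newcommand{\nor}{\mathrm{nor}}
\newcommand{\sing}{\mathrm{sin}}
\DeclareMathOperator{\Lat}{Lat}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Logmodularity and similarity of nests in von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Similarity Theorem for nests from $\bh$ to every von Neumann algebra $\M$ with separable predual. An order isomorphism of nests is implemented by an invertible element of $\M$ if and only if it preserves the equivalence classes of intervals and is implemented by a partial isometry on the parts of the nests that carry invariant normal states. The invertible element can then be taken arbitrarily close to a unitary. It follows that the $\M$-reflexive logmodular algebras are exactly the nest subalgebras, which completes a theorem of Bhat and Kumar. For an arbitrary weak$^*$ closed subalgebra of $\M$, we show that logmodularity is equivalent to a condition in the weak operator topology involving no inverses, and that it implies the F.~and M.~Riesz theorem. In particular, every weak$^*$ closed logmodular algebra has a unique predual. These results rest on a Schr\"oder--Bernstein theorem for non-selfadjoint algebras.
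\end{abstract}

\keywords{Logmodular algebra, factorization, nest, similarity theorem, F.~and M.~Riesz theorem}
\subjclass[2020]{Primary: 47L35. Secondary: 46L10, 47L30, 46K50}

\maketitle

\section{Introduction}

By the Gram--Schmidt process, an invertible matrix is a unitary times an invertible upper triangular matrix. This can be read as a factorization theorem for positive matrices, or as saying that similar flags in $\mathbb{C}^n$ are unitarily equivalent. Both statements fail on an infinite dimensional Hilbert space $\h$. Using work of Andersen \cite{An}, Larson \cite{La} showed that the algebra of a complete nest has factorization in $\bh$ only when the nest is countable. What survives is an approximate statement, the Similarity Theorem of Davidson \cite{Da1,Da2}. It says that every dimension preserving order isomorphism between complete nests is implemented by an invertible operator, which may be chosen close to a unitary. As a consequence every nest algebra is \emph{logmodular}: the operators $a^*a$, with $a$ and $a^{-1}$ in the algebra, are norm dense among the positive invertible operators.

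Logmodular algebras were introduced by Hoffman \cite{Ho} in function theory, and by Blecher and Labuschagne \cite{BL1} in the noncommutative setting. After work of Paulsen and Raghupathi \cite{PR} and Juschenko \cite{Ju} on matrix algebras, Bhat and Kumar \cite{BK} proved that the invariant projections of a logmodular subalgebra of a von Neumann algebra commute, and that in a factor they form a nest. Recently Jia and Ji \cite{JJ} showed that a weakly closed algebra with factorization in $\bh$ is a nest algebra. Does every nest in a von Neumann algebra give a logmodular algebra? More generally, when are two such nests similar? In a finite von Neumann algebra, Arveson's factorization theorem \cite{Ar} shows that similar nests are unitarily equivalent, so the dimensions of intervals cannot be the only invariant. Pitts \cite{Pi} determined the nests in a factor that have exact factorization. We know of no earlier classification up to similarity that covers factors of types II$_\infty$ and III.

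A second question is how much of the theory of $H^\infty$ follows from logmodularity alone. The F.~and M.~Riesz theorem and the Gleason--Whitney theorem have been extended to maximal subdiagonal algebras by Blecher and Labuschagne \cite{BL2,BL3} and Ueda \cite{Ue}, and so has Ando's theorem \cite{Ando} on uniqueness of the predual. These proofs use a normal conditional expectation that is multiplicative on the algebra. A logmodular algebra need not have one, as continuous nests in $\bh$ show.

In this article we address both questions. We give complete invariants for similarity of nests in any von Neumann algebra with separable predual (Theorem \ref{thm:sim}), and deduce that the relatively reflexive logmodular algebras are exactly the nest subalgebras. For general weak$^*$ closed algebras we prove that logmodularity can be tested on finitely many vectors at a time, and that it always implies the F.~and M.~Riesz theorem (Theorem \ref{thm:local}). The common tool is Theorem \ref{thm:SB}, which turns two one-sided comparisons of projections in the strong topology into an exact, almost isometric equivalence. Neither Andersen's theorem nor the Similarity Theorem for $\bh$ is used.

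Some of the techniques are adapted from other places. The back and forth construction is in the spirit of \cite{El,KOS}. Our cut-off elements play the role of the peak functions of Amar and Lederer \cite{AL}, and the resolvents in Lemma \ref{lem:nestRiesz} are used as in \cite{Ue}. Lemma \ref{lem:erdos} is a relative form of the density theorem of Erdos \cite{Er}, proved with the wandering vector argument of Hardy space theory.

\section{Definitions, examples and main results}

Throughout, $\M$ is a von Neumann algebra on a separable Hilbert space $\h$. \emph{Subalgebras of $\M$ are unital and weak$^*$ closed.} We write $\A^{-1}$ for the group of invertible elements of a subalgebra $\A$, and $\M_+^{-1}$ for the set of positive invertible elements of $\M$. For projections, $p^\perp=1-p$, and $p\sim q$ denotes Murray--von Neumann equivalence.

Nothing below changes if $\h$ is replaced by $\h\otimes\ell^2$. So we assume that every normal functional $\rho$ has the form $\langle\,\cdot\,\zeta,\zeta'\rangle$ with $\|\zeta\|=\|\zeta'\|=\|\rho\|^{1/2}$, where $\zeta=\zeta'$ if $\rho$ is positive. In particular $\M$ has a separating unit vector $\xi_0$, and a bounded sequence $(x_n)$ in $\M$ converges strongly as soon as $(x_n\xi_0)$ converges.

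Every $\rho\in\M^*$ is the sum of its normal part $\rho_\nor$ and its singular part $\rho_\sing$, and $\|\rho\|=\|\rho_\nor\|+\|\rho_\sing\|$. This decomposition commutes with the maps $\rho\mapsto\rho(x\,\cdot\,y)$ for $x,y\in\M$. See \cite[Chapter III]{Ta}.

Let $\Lat_\M\A$ be the set of projections $p\in\M$ with $p^\perp\A p=0$. For a set $\E$ of projections in $\M$, let $\Alg_\M\E$ be the algebra of all $x\in\M$ with $p^\perp xp=0$ for every $p\in\E$. The algebra $\A$ is \emph{$\M$-reflexive} if $\A=\Alg_\M\Lat_\M\A$. A \emph{nest} is a totally ordered set of projections containing $0$ and $1$; completeness is not assumed. If $\E$ is a nest, then $\Alg_\M\E$ is called a \emph{nest subalgebra}.

\begin{definition}\label{def:log}
Let $\A$ be a subalgebra of $\M$.
\begin{enumerate}
\item $\A$ is \emph{logmodular} if $\{a^*a: a\in\A^{-1}\}$ is norm dense in $\M_+^{-1}$.
\item $\A$ is \emph{locally logmodular} if, for every $h\in\M_+^{-1}$, the identity belongs to the weak operator closure of the set of products $ba$, and also to that of the set of products $ab$, where
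\begin{equation}\label{eq:pair}
a,b\in\A,\qquad a^*a\le h,\qquad b^*hb\le 1 .
\end{equation}
\item $\A$ has the \emph{Riesz property} if $\rho_\nor$ annihilates $\A$ whenever $\rho\in\M^*$ does.
\end{enumerate}
\end{definition}

\begin{remark}\label{rem:def}
Under \eqref{eq:pair}, both $ab$ and $h^{1/2}bah^{-1/2}$ are contractions. Hence the weak closures in (2) may be replaced by strong closures. In (3) it suffices to show that $\rho_\nor(1)=0$ for every $\rho$ annihilating $\A$, because this can then be applied to $\rho(a\,\cdot)$ for $a\in\A$.
\end{remark}

Our first main result applies to all subalgebras.

\begin{theorem}\label{thm:local}
A subalgebra of $\M$ is logmodular if and only if it is locally logmodular. Every logmodular subalgebra has the Riesz property.
\end{theorem}

The proof is given in Section \ref{sec:local}. The second assertion has the following consequences.

\begin{corollary}
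Let $\A$ be a logmodular subalgebra of $\M$. Then every norm preserving extension to $\M$ of a weak$^*$ continuous functional on $\A$ is normal, and $\A$ has a unique predual.
\end{corollary}

\begin{proof}
Let $\rho$ be such an extension, and let $\psi$ be any normal extension. The Riesz property applied to $\rho-\psi$ shows that $\rho_\nor$ is an extension too, so $\rho_\sing=0$.

The Riesz property also says that the annihilator of $\A$ in $\M^*$ is the $\ell^1$-sum of its normal and singular parts. Passing to quotients, the separable predual $\A_*$ of $\A$ is an $\ell^1$-summand in its bidual. By Pfitzner's theorem \cite{Pf}, a separable Banach space with this property is the unique predual of its dual.
\end{proof}

We turn to nests. The invariant that supplements dimension is the following.

\begin{definition}
Let $\E$ be a nest in $\M$. A normal positive functional $\varphi$ is \emph{$\E$-central} if $\varphi(px)=\varphi(xp)$ for all $p\in\E$ and $x\in\M$. Let $r(\E)$ be the supremum of the supports of all such functionals.
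\end{definition}

An $\E$-central functional is invariant under conjugation by $2p-1$ for $p\in\E$, so its support commutes with $\E$. The set of $\E$-central functionals is stable under conjugation by unitaries of $\E'\cap\M$. Therefore $r(\E)$ is a \emph{central} projection of $\E'\cap\M$. Taking a countable sum, we see that $r(\E)$ is the support of a single $\E$-central functional.

\begin{example}\label{ex:r}
(i) For a complete nest in a type I factor, $r(\E)$ is the sum of the atoms. Indeed, a trace class operator commuting with $\E$ is supported on the atoms.

(ii) If $\M$ is finite, then $r(\E)=1$ for every nest. The same holds for a nest in $\N\otimes1\subseteq\N\bar\otimes\M_0$, with $\N$ finite and $\M_0$ arbitrary, as one sees from product states.

(iii) Let $\E$ be the Volterra nest in $1\otimes\B(L^2[0,1])\subseteq\M_0\bar\otimes\B(L^2[0,1])$. Restricting functionals to the second factor and using (i), we get $r(\E)=0$.
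\end{example}

Let $\theta:\E\to\F$ be an order isomorphism of nests in $\M$. An invertible $s\in\M$ \emph{implements} $\theta$ if it maps $p\h$ onto $\theta(p)\h$ for every $p\in\E$. Here is our second main result.

\begin{theorem}[Similarity Theorem]\label{thm:sim}
For an order isomorphism $\theta:\E\to\F$ between nests in $\M$, the following are equivalent.
\begin{enumerate}
\item Some invertible element of $\M$ implements $\theta$.
\item For every $\eps>0$, $\theta$ is implemented by an invertible $s\in\M$ with $\|s\|,\|s^{-1}\|\le1+\eps$.
\item Both of the following hold:
\begin{enumerate}
\item[(a)] $q-p\sim\theta(q)-\theta(p)$ in $\M$ whenever $p\le q$ in $\E$;
\item[(b)] there is $w\in\M$ with $w^*w=r(\E)$, $ww^*=r(\F)$ and $wp=\theta(p)w$ for all $p\in\E$.
\end{enumerate}
\end{enumerate}
\end{theorem}

We prove this in Section \ref{sec:nests}, and first look at what it says in special cases.

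\begin{example}
For complete nests in a type I factor, (b) follows from (a) by Example \ref{ex:r}(i). This is Davidson's theorem, apart from his additional conclusion that $s$ may be taken to be a compact perturbation of a unitary. In a finite algebra, (b) says that a unitary implements $\theta$.

In a factor of type III, (a) holds automatically, so (b) is the only obstruction. In particular, if $r(\E)=r(\F)=0$, then every order isomorphism is implemented. However, two continuous nests in a type III factor need not be similar. Take $\M=\N\bar\otimes\M_0$ with $\N$ a II$_1$ factor and $\M_0$ a type III factor. Then $\M\cong\M\bar\otimes\B(L^2[0,1])$, so by Example \ref{ex:r} it contains continuous nests with $r=1$ and with $r=0$.
\end{example}

Bhat and Kumar \cite{BK} proved that an $\M$-reflexive logmodular algebra in a factor is a nest subalgebra. We obtain the converse, and both directions hold in every $\M$.

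\begin{corollary}\label{cor:refl}
An $\M$-reflexive subalgebra of $\M$ is logmodular if and only if it is a nest subalgebra. If $\M$ is a factor and $\E$ is a set of projections in $\M$, then $\Alg_\M\E$ is logmodular if and only if $\E$ is totally ordered.
\end{corollary}

\section{Proof of the local criterion}\label{sec:local}

We begin with a standard description of singular functionals.

\begin{lemma}\label{lem:sing}
Let $\rho\in\M^*$ and let $e\in\M$ be a projection. There are projections $p_k\le e$ decreasing to $0$ such that $\rho_\sing((e-p_k)x)=0$ for all $k$ and all $x\in\M$.
\end{lemma}

\begin{proof}
Write $\rho_\sing$ as a linear combination of four singular positive functionals, and let $\sigma$ be their sum. By \cite[Theorem III.3.8]{Ta}, every nonzero projection majorizes a nonzero projection on which $\sigma$ vanishes. So $e$ is the sum of a sequence of mutually orthogonal projections on which $\sigma$ vanishes. Let the $p_k$ be the tails of this sum and use the Cauchy--Schwarz inequality.
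\end{proof}

The Riesz property comes from a counting argument: there are uncountably many elements to be factored, but $\h$ is separable.

\begin{proposition}\label{prop:riesz}
A locally logmodular subalgebra $\A$ of $\M$ has the Riesz property.
\end{proposition}

\begin{proof}
Suppose that $\rho$ annihilates $\A$, $\|\rho\|\le1$, and $|\rho_\nor(1)|=3\eps>0$. Write $\rho_\nor=\langle\,\cdot\,\zeta,\zeta'\rangle$ with $\|\zeta\|,\|\zeta'\|\le1$. For a projection $p\in\M$, consider the weak$^*$ compact set
\[
\K(p)=\{g\in\A:\ \|g\|\le2,\ \|pg\|\le\eps,\ \|g\zeta-\zeta\|\le\eps\}.
\]
Take $p_k$ from Lemma \ref{lem:sing} with $e=1$. If $g\in\K(p_k)$, then $0=\rho(g)=\rho_\nor(g)+\rho_\sing(p_kg)$, which gives $|\rho_\nor(1)|\le2\eps$. Hence $\K(p_k)$ is empty for every $k$.

The sets $\K(p_k-p_m)$, $m>k$, decrease with $m$ and have intersection $\K(p_k)$. By compactness one of them is empty. Repeating this with $m$ in place of $k$, we obtain infinitely many mutually orthogonal projections $q$ with $\K(q)=\emptyset$. Label them $q_s$, where $s$ runs over the rationals in $(0,1)$, and put
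\[
h_\lambda=1+\sum_{s<\lambda}q_s\qquad(0\le\lambda\le1).
\]
Then $1\le h_\lambda\le2$.

Choose $n$ with $2/n\le\eps^2$, and set $\eta=\eps/(3n)$. For each $\lambda$ there are $a_\lambda,b_\lambda\in\A$ with
\[
a_\lambda^*a_\lambda\le h_\lambda,\qquad b_\lambda^*h_\lambda b_\lambda\le1,\qquad \|b_\lambda a_\lambda\zeta-\zeta\|<\eta.
\]
As $\h$ is separable, $\|a_\lambda\zeta-a_\mu\zeta\|<\eta$ for some $\lambda<\mu$. Put $c=b_\mu a_\lambda$, and let $q=q_s$ for some $s$ with $\lambda\le s<\mu$. Since $\|b_\mu\|\le1$, we have $\|c\zeta-\zeta\|<2\eta$. Moreover
\[
c^*h_\mu c\le a_\lambda^*a_\lambda\le h_\lambda\le h_\mu-q.
\]
Iterating this inequality gives
\[
\|c^i\|\le\sqrt2\quad(i\ge0),\qquad \sum_{i<n}(c^i)^*qc^i\le h_\mu\le2 .
\]
Let $g=\frac1n\sum_{i=0}^{n-1}c^i\in\A$. Then $\|g\|\le\sqrt2$, and $\|qg\|^2\le2/n\le\eps^2$ by the Cauchy--Schwarz inequality. Also $\|c^i\zeta-\zeta\|\le2\sqrt2\,i\eta\le\eps$ for $i<n$. Thus $g\in\K(q)$, a contradiction.
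\end{proof}

We shall use the Riesz property only through the next lemma, which converts smallness in the strong topology into smallness in norm.

\begin{lemma}\label{lem:cut}
Let $\A$ have the Riesz property, and let $(x_n)$ be a bounded sequence in $\M$ tending strongly to $0$. Given $\eps>0$ and a finite set $X\subseteq\h$, there is a contraction $g\in\A$ such that
\[
\|g-g^*\|\le\eps,\qquad \|g\chi-\chi\|\le\eps\quad(\chi\in X),
\]
and $\|x_ng\|\le\eps$ for infinitely many $n$.
\end{lemma}

\begin{proof}
The first step is the noncommutative Egoroff theorem, whose proof we recall. Pass to a subsequence with $\|x_n\xi_0\|^2\le4^{-n}$. Put $y_m=\sum_{n=1}^m2^nx_n^*x_n$. For $\lambda>0$, let $t_\lambda$ be the strong limit of the decreasing sequence $(1+\lambda y_m)^{-1}$. Then
\[
\langle(1-t_\lambda)\xi_0,\xi_0\rangle\le\lambda,\qquad
x_nt_\lambda x_n^*\le x_n(1+\lambda2^nx_n^*x_n)^{-1}x_n^*\le\lambda^{-1}2^{-n}.
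\]
Let $e_\lambda$ be the spectral projection of $t_\lambda$ for $[\frac12,1]$. Since $e_\lambda\le2t_\lambda$, we have $\|x_ne_\lambda\|\to0$ as $n\to\infty$. Since $1-e_\lambda\le2(1-t_\lambda)$, we have $e_\lambda\to1$ strongly as $\lambda\to0$.

Let $C$ be the convex set of all $t\in\M$ such that $0\le t\le1$, $\|x_nt\|\to0$, and $\|t\chi-\chi\|\le\eps/2$ for $\chi\in X$. Let $\rho\in\M^*$ annihilate $\A$. By Lemma \ref{lem:sing} applied to $e_\lambda$, every strong neighbourhood of $1$ contains a projection $t\in C$ with $\rho_\sing(t)=0$. As $\rho_\nor(1)=0$, it follows that $\inf_{t\in C}|\rho(t)|=0$.

By the Hahn--Banach theorem, the distance from $C$ to $\A$ is therefore zero. After a slight rescaling we find a contraction $g\in\A$ as close in norm to an element of $C$ as we wish. Such a $g$ has the required properties.
\end{proof}

The following fact about partial isometries is well known.

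\begin{lemma}\label{lem:ext}
Let $u$ be a partial isometry in a von Neumann algebra $\N$, and let $p=u^*u$. There are unitaries $U_k\in\N$ with $U_kp\to u$ strongly.
\end{lemma}

\begin{proof}
Cutting by a central projection, we may assume that $p$ is finite or properly infinite. Equivalent finite projections have equivalent complements, so in the first case $u$ extends to a unitary. In the second case write $p=\sum_{i\ge1}p_i$ with $p_i\sim p$, and let $P_k=\sum_{i\le k}p_i$. Then $p-P_k\sim p$, so that $1-P_k\sim1\sim1-uP_ku^*$. Hence $uP_k$ extends to a unitary $U_k$, and $U_kp-u=(U_k-u)(p-P_k)\to0$ strongly.
\end{proof}

We need an approximate version of this for non-selfadjoint algebras. It is important that the constant below does not depend on the algebra.

\begin{lemma}\label{lem:rot}
For each $\eps>0$ there is $\delta(\eps)>0$ with the following property. Let $\B$ be a unital norm closed algebra of Hilbert space operators, let $y,y'\in\B$ be contractions, and let $\zeta$ be a vector with $\|\zeta\|\le5$. If
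\[
\|y'-y^*\|\le\delta(\eps)\quad\text{and}\quad\|y\zeta\|\ge\|\zeta\|-\delta(\eps),
\]
then there is $l\in\B^{-1}$ with $\|l\|,\|l^{-1}\|\le1+\eps$ and $\|l\zeta-y\zeta\|\le\eps$.
\end{lemma}

\begin{proof}
Otherwise there are $\B_n,y_n,y_n',\zeta_n$ satisfying the hypotheses with $1/n$ in place of $\delta(\eps)$, for which the conclusion fails. On the ultraproduct of the Hilbert spaces along a free ultrafilter, they define a contraction $y$, the operator $y'=y^*$, and a vector $\zeta$ with $\|y\zeta\|=\|\zeta\|$.

Let $\N$ be the von Neumann algebra generated by $y$ and $1$, and let $p$ be the spectral projection of $y^*y$ for $\{1\}$. Then $yp$ is a partial isometry with initial projection $p$, and $p\zeta=\zeta$. By Lemma \ref{lem:ext}, $\|U\zeta-y\zeta\|<\eps$ for some unitary $U\in\N$. Write $U=e^{iT}$ with $T\in\N$ selfadjoint. By the Kaplansky density theorem, there is a noncommutative polynomial $P$ such that $P(y,y^*)$ is selfadjoint and $\|e^{iP(y,y^*)}\zeta-y\zeta\|<\eps$.

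The ultraproduct of the elements $l_n=e^{iP(y_n,y_n')}\in\B_n^{-1}$ is the unitary $e^{iP(y,y^*)}$. So $\|l_n\|$ and $\|l_n^{-1}\|$ tend to $1$ along the ultrafilter, and some $l_n$ satisfies the conclusion. This is a contradiction.
\end{proof}

For projections $e,f$ in a subalgebra $\A$, write $e\precsim_{\mathrm{loc}}f$ if $e$ belongs to the strong closure of
\[
\{ba:\ a\in f\A e,\ b\in e\A f,\ \|a\|\le1,\ \|b\|\le1\}.
\]
We can now prove the Schr\"oder--Bernstein theorem on which both main results depend.

\begin{theorem}\label{thm:SB}
Let $\A$ have the Riesz property, and let $e,f\in\A$ be projections with $e\precsim_{\mathrm{loc}}f$ and $f\precsim_{\mathrm{loc}}e$. Then for every $\eps>0$ there are $a\in f\A e$ and $b\in e\A f$ such that
\[
ba=e,\qquad ab=f,\qquad \|a\|,\|b\|\le1+\eps .
\]
\end{theorem}

\begin{proof}
Call $(v,w)$ a \emph{$\delta$-pair} if $v\in f\A e$ and $w\in e\A f$ are contractions with $\|w-v^*\|\le\delta$.

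\smallskip
\emph{Step 1. For $\delta>0$ and a finite set $X\subseteq e\h$, there is a $\delta$-pair with $\|wv\chi-\chi\|\le\delta$ for $\chi\in X$. For a finite set $X\subseteq f\h$, the same holds with $vw$ in place of $wv$.}

By symmetry we need only prove the first statement. Take contractions $c_n\in f\A e$ and $d_n\in e\A f$ with $d_nc_n\to e$ strongly, and put $x_n=c_n-d_n^*$. Then $x_n=x_ne$, and for $\chi\in e\h$,
\[
\|x_n\chi\|^2\le2\|\chi\|^2-2\re\langle d_nc_n\chi,\chi\rangle\longrightarrow0 .
\]
Apply Lemma \ref{lem:cut} with $\delta/3$ to get $g$. Fix $n$ such that $\|x_ng\|\le\delta/3$ and $\|d_nc_n\chi-\chi\|\le\delta/3$ for $\chi\in X$. Put $v=c_nge$ and $w=egd_n$. The identity $v-w^*=x_nge+d_n^*(g-g^*)e$ shows that $(v,w)$ is a $\delta$-pair. For $\chi\in X$ we have $wv\chi=(eg)(d_nc_n)g\chi$, and each of these three contractions moves $\chi$ by at most $\delta/3$.

\smallskip
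\emph{Step 2. The inductive construction.}

Assume $\eps\le1$, and choose $\eps_n>0$ with $\prod_n(1+\eps_n)^2\le1+\eps$. Choose a decreasing sequence $\delta_n>0$ with $\delta_n\le\eps_n$ and $3\delta_n\le\delta(\eps_n)$, where $\delta(\cdot)$ is given by Lemma \ref{lem:rot}. Let $\xi=e\xi_0$ and $\eta=f\xi_0$.

We shall construct $\delta_n$-pairs $(v_n,w_n)$, together with invertible elements $k_n$ of $f\A f$ and $l_n$ of $e\A e$, such that $k_n^{\pm1}$ and $l_n^{\pm1}$ have norm at most $\prod_{j<n}(1+\eps_j)$. Put $b_0=0$, and
\[
a_n=k_nv_nl_n^{-1},\qquad b_n=l_nw_nk_n^{-1},\qquad
X_n=\begin{cases}\{\xi,\ b_{n-1}\eta\}&n\text{ odd},\\ \{\eta,\ a_{n-1}\xi\}&n\text{ even}.\end{cases}
\]
Thus $\|a_n\|,\|b_n\|\le1+\eps\le2$. For odd $n$ we require
\begin{align}
\|w_nv_n\chi-\chi\|&\le\delta_n &&(\chi\in l_n^{-1}X_n),\label{eq:good}\\
\|b_{n+1}a_n\chi-\chi\|&\le6\eps_n &&(\chi\in X_n).\label{eq:link}
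\end{align}
For even $n$ we require the same with the letters $v,l,a$ interchanged with $w,k,b$ respectively.

Start with $k_1=f$, $l_1=e$, and a $\delta_1$-pair satisfying \eqref{eq:good}. Suppose that stage $n$ has been reached and \eqref{eq:good} holds. By symmetry we may take $n$ odd. Write $Y=l_n^{-1}X_n=\{\chi_1,\chi_2\}$; these vectors have norm at most $3$. By Step 1 there is a $\delta_{n+1}$-pair with
\[
\|v_{n+1}w_{n+1}\chi-\chi\|\le\delta_{n+1}\qquad(\chi\in v_nY\cup\{k_n^{-1}\eta\}).
\]
Put $k_{n+1}=k_n$. Since $k_n^{-1}a_n\xi=v_nl_n^{-1}\xi\in v_nY$, the even form of \eqref{eq:good} holds at stage $n+1$.

To define $l_{n+1}$, consider the contractions $y=w_nv_{n+1}$ and $y'=w_{n+1}v_n$ in $e\A e$. They satisfy
\[
\|y'-y^*\|\le2\delta_n,\qquad \|yy'\chi-\chi\|\le2\delta_n\quad(\chi\in Y).
\]
Let $e\A e$ act diagonally on $e\h\oplus e\h$, and let $\zeta=y'\chi_1\oplus y'\chi_2$. Then $\|\zeta\|\le\|\chi_1\oplus\chi_2\|\le5$, and
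\[
\|y\zeta\|\ge\|\chi_1\oplus\chi_2\|-2\sqrt2\,\delta_n\ge\|\zeta\|-3\delta_n .
\]
Lemma \ref{lem:rot} gives an invertible element $l$ of $e\A e$ with $\|l^{\pm1}\|\le1+\eps_n$ and
\[
\|ly'\chi-\chi\|\le\eps_n+2\delta_n\le3\eps_n\qquad(\chi\in Y).
\]
Set $l_{n+1}=l_nl$. Then $b_{n+1}a_n=l_n(ly')l_n^{-1}$, and \eqref{eq:link} follows because $\|l_n\|\le2$.

\smallskip
\emph{Step 3. Passage to the limit.}

Let $n$ be odd. Since $\xi\in X_n$ and $a_n\xi\in X_{n+1}$, the two forms of \eqref{eq:link} give
\[
\|a_{n+2}\xi-a_n\xi\|\le2\|\xi-b_{n+1}a_n\xi\|+\|a_{n+2}b_{n+1}a_n\xi-a_n\xi\|\le12\eps_n+6\eps_{n+1}.
\]
These bounds are summable and $a_n\xi=a_n\xi_0$. So the $a_n$ with $n$ odd converge strongly to some $a\in f\A e$. In the same way the $b_n$ with $n$ even converge strongly to some $b\in e\A f$. Both limits have norm at most $1+\eps$. Finally \eqref{eq:link} yields $ba\xi_0=e\xi_0$ and $ab\xi_0=f\xi_0$. As $\xi_0$ is separating, $ba=e$ and $ab=f$.
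\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $\A$ be logmodular and $h\in\M_+^{-1}$. For $0<t<1$ there is $c\in\A^{-1}$ with $t^2h\le c^*c\le t^{-2}h$. The elements $a=tc$ and $b=tc^{-1}$ satisfy \eqref{eq:pair}, and $ab=ba=t^2$. So $\A$ is locally logmodular. By Proposition \ref{prop:riesz}, it has the Riesz property.

Conversely, let $\A$ be locally logmodular and $h\in\M_+^{-1}$. Put $S=\operatorname{diag}(1,h^{1/2})$ and
\[
\widetilde\A=S\,M_2(\A)\,S^{-1}=\begin{bmatrix}\A&\A h^{-1/2}\\ h^{1/2}\A&h^{1/2}\A h^{-1/2}\end{bmatrix}\subseteq M_2(\M).
\]
The algebra $\A$ has the Riesz property by Proposition \ref{prop:riesz}. This property passes to $M_2(\A)$, since normal parts are computed entrywise, and then to the similar algebra $\widetilde\A$.

Let $e=\operatorname{diag}(1,0)$ and $f=\operatorname{diag}(0,1)$, which belong to $\widetilde\A$. Condition \eqref{eq:pair} says exactly that the off-diagonal entries $ah^{-1/2}$ and $h^{1/2}b$ are contractions. Their two products are $ab$ and $h^{1/2}bah^{-1/2}$. So local logmodularity gives $e\precsim_{\mathrm{loc}}f$ and $f\precsim_{\mathrm{loc}}e$ in $\widetilde\A$. By Theorem \ref{thm:SB}, for each $\eps>0$ there is $a\in\A^{-1}$ with $\|ah^{-1/2}\|\le1+\eps$ and $\|h^{1/2}a^{-1}\|\le1+\eps$. This means that $(1+\eps)^{-2}h\le a^*a\le(1+\eps)^2h$. Hence $\A$ is logmodular.
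\end{proof}

\section{Similarity of nests}\label{sec:nests}

We first study a single nest $\G$ in $\M$. Let
\[
\A=\Alg_\M\G,\qquad \D=\G'\cap\M\subseteq\A,\qquad r=r(\G).
\]
Fix a vector $\xi_1$ such that $\langle\,\cdot\,\xi_1,\xi_1\rangle$ is $\G$-central with support $r$. Since $\M'\xi_1$ is dense in $r\h$, a bounded net $(x_i)$ in $\M r$ converges strongly as soon as $(x_i\xi_1)$ converges.

For a finite subnest $F=\{0=g_0<g_1<\dots<g_m=1\}$ of $\G$, put $e_i=g_i-g_{i-1}$ and
\[
\Delta_F(x)=\sum_ie_ixe_i,\qquad T_F(x)=\sum_{i<j}e_ixe_j .
\]
Finite subnests are directed by inclusion. Centrality of the functional implies that
\begin{equation}\label{eq:orth}
\text{for each } x\in\M,\text{ the vectors } e_ixe_j\xi_1\text{ are mutually orthogonal.}
\end{equation}
Let $\R=\bigcup_FT_F(\M)$. This is the linear span of the corners $p\M p^\perp$ with $p\in\G$, and it is a two-sided ideal of $\A$.

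Our first lemma shows that, away from $r$, the identity can be approximated by strictly triangular contractions.

\begin{lemma}\label{lem:erdos}
If $\rho\in\M^*$ annihilates $\R$, then $\rho_\nor(r^\perp)=0$. Moreover, $r^\perp$ lies in the strong closure of the unit ball of $\R$.
\end{lemma}

\begin{proof}
For $p\in\G$ the functional $\rho(p\,\cdot\,p^\perp)$ is zero, and hence so is its normal part. Thus $\rho_\nor$ annihilates $\R$. Write $\rho_\nor=\langle\,\cdot\,\xi,\eta\rangle$, and let $K$ and $K_0$ be the closures of $\A\xi$ and $\R\xi$. Then $\eta\perp K_0$, $\R K\subseteq K_0$ and $\A K_0\subseteq K_0$.

Decompose $\xi=\zeta+\zeta_0$ with $\zeta\in K\ominus K_0$ and $\zeta_0\in K_0$. The positive functional $\langle\,\cdot\,\zeta,\zeta\rangle$ vanishes on $\R$, and so also on the adjoints of its elements. Since $px-xp=pxp^\perp-p^\perp xp$, it is $\G$-central. Therefore $r^\perp\zeta=0$, and $r^\perp\xi=r^\perp\zeta_0\in K_0$. This gives $\rho_\nor(r^\perp)=0$.

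Now let $\psi$ be a normal functional, and let $\rho\in\M^*$ be a norm preserving extension of $\psi|_\R$. The first part, applied to $\rho-\psi$, gives
\[
|\psi(r^\perp)|=|\rho_\nor(r^\perp)|\le\|\psi|_\R\|.
\]
By the Hahn--Banach theorem, $r^\perp$ is in the weak$^*$ closure of the unit ball of $\R$. By convexity it is in the strong closure.
\end{proof}

On $r$ itself we use \eqref{eq:orth}, which bounds triangular truncation uniformly in $F$.

\begin{lemma}\label{lem:nestRiesz}
The algebra $\A$ has the Riesz property.
\end{lemma}

\begin{proof}
Let $\rho$ annihilate $\A$. By Lemma \ref{lem:erdos} and Remark \ref{rem:def}, it is enough to show that $\rho_\nor(r)=0$. Take $p_k\le r$ from Lemma \ref{lem:sing} with $e=r$, and fix $t>0$. For given $k$ and $F$, put
\[
z=t\bigl(\Delta_F(p_k)+2T_F(p_k)\bigr)\in r\M r .
\]
Then $\re z=tp_k$, and $\|z\xi_1\|\le2t\|p_k\xi_1\|$ by \eqref{eq:orth}. So $r+z$ has an inverse $y$ in $r\M r$, and $y$ is a contraction. It belongs to $\Alg_\M F$, because $r+z$ is block triangular with invertible diagonal blocks. From $\re y=y^*(r+tp_k)y$ and $r-y=yz$ we get
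\begin{equation}\label{eq:peak}
\|y\|\le1,\qquad\|p_ky\|\le t^{-1/2},\qquad\|(r-y)\xi_1\|\le2t\|p_k\xi_1\|.
\end{equation}

Let $y_k$ be a weak$^*$ cluster point of these elements as $F$ increases. Then $y_k\in\A\cap r\M r$, and $y_k$ also satisfies \eqref{eq:peak}. In particular $y_k\to r$ strongly as $k\to\infty$. Since
\[
0=\rho(y_k)=\rho_\nor(y_k)+\rho_\sing(p_ky_k),
\]
we obtain $|\rho_\nor(r)|\le\|\rho\|t^{-1/2}$. Now let $t\to\infty$.
\end{proof}

The next lemma will account for the necessity of condition (b). For finite $\M$ it gives the conditional expectation considered by Arveson \cite{Ar}.

\begin{lemma}\label{lem:Phi}
For every $x\in\M$, the net $\Delta_F(x)r$ converges strongly to an element $\Phi(x)\in\D r$. The map $\Phi$ is a $\D$-bimodule map with $\Phi(1)=r$, and it is multiplicative on $\A$.
\end{lemma}

\begin{proof}
If $F\subseteq F'$, then \eqref{eq:orth} for $F'$, applied to $\Delta_F(x)$, gives
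\[
\|\Delta_F(x)\xi_1-\Delta_{F'}(x)\xi_1\|^2=\|\Delta_F(x)\xi_1\|^2-\|\Delta_{F'}(x)\xi_1\|^2 .
\]
So $\Delta_F(x)\xi_1$ converges, and the bounded net $\Delta_F(x)r$ converges strongly. The limit commutes with $\G$, so it lies in $\D r$. As $r$ is central in $\D$, the bimodule property follows and $\Phi(x)=r\Phi(x)$. For $a,b\in\A$ we have $\Delta_F(ab)=\Delta_F(a)\Delta_F(b)$, and hence
\[
\Delta_F(ab)r=\Delta_F(a)r\,\Phi(b)+\Delta_F(a)\bigl(\Delta_F(b)r-\Phi(b)\bigr)\longrightarrow\Phi(a)\Phi(b).\qedhere
\]
\end{proof}

We now classify the projections of $\D$ up to equivalence in $\A$.

\begin{proposition}\label{prop:equiv}
For projections $e,f\in\D$, the following are equivalent.
\begin{enumerate}
\item There are $a\in f\A e$ and $b\in e\A f$ with $ba=e$ and $ab=f$.
\item For each $\eps>0$ there are such $a$ and $b$ of norm at most $1+\eps$.
\item $e(q-p)\sim f(q-p)$ in $\M$ whenever $p\le q$ in $\G$, and $er\sim fr$ in $\D$.
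\end{enumerate}
\end{proposition}

\begin{proof}
Clearly (2) implies (1). Assume (1). Compression to $q-p$ and the map $\Phi$ are both multiplicative on $\A$. Applying them to $a$ and $b$, and taking polar decompositions in $\M$ and in $\D$ respectively, we obtain (3).

Assume (3). By Lemma \ref{lem:nestRiesz}, Theorem \ref{thm:SB} and symmetry, (2) will follow once we show that $e\precsim_{\mathrm{loc}}f$. Fix a finite set $X\subseteq e\h$ and $0<\eps\le1$.

By Lemma \ref{lem:erdos}, there are a finite subnest $F$ and a contraction $c\in T_F(\M)$ with $\|cr^\perp\chi-r^\perp\chi\|\le\eps$ for $\chi\in X$. Compressing, we may assume that $c=(er^\perp)c(er^\perp)$. Let $\N=\Delta_F(\M)$, a von Neumann algebra containing $\D$. The first half of (3), applied to the intervals of $F$, gives $u\in\N$ with $u^*u=e$ and $uu^*=f$. The second half gives $w\in\D$ with $w^*w=er$ and $ww^*=fr$.

We adjust $u$ so that it nearly extends $w$. Apply Lemma \ref{lem:ext} to the partial isometry $wu^*\in f\N f$, whose initial projection is $uru^*$. If $U_n\in f\N f$ are the resulting unitaries and $u_n=U_nu$, then
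\[
u_n\in f\N e,\qquad u_n^*u_n=e,\qquad x_n:=u_nr-w\longrightarrow0\ \text{ strongly}.
\]
By Lemma \ref{lem:cut}, there are a contraction $g\in\A$ and an index $n$ such that
\[
\|g-g^*\|\le\eps,\qquad\|x_ng\|\le\eps,\qquad\|gr\chi-r\chi\|\le\eps\quad(\chi\in X).
\]
Since $x_n=x_ner$, these estimates persist when $g$ is compressed to $er$. So we may assume that $g=(er)g(er)$. Then $k=g+c$ is a contraction in $e\A e$, and $\|k\chi-\chi\|\le2\eps$ for $\chi\in X$.

Now define
\[
a=wg+u_nc,\qquad b=gw^*+cu_n^* .
\]
The elements $u_nc$ and $cu_n^*$ belong to $T_F(\M)\subseteq\A$. Hence $a\in f\A e$ and $b\in e\A f$. Further,
\[
\|u_nk-a\|=\|x_ng\|\le\eps,\qquad\|ku_n^*-b\|=\|x_ng^*\|\le3\eps .
\]
It follows that $\|a\|,\|b\|\le1+3\eps$ and $\|ba-k^2\|\le7\eps$. Therefore
\[
\|ba\chi-\chi\|\le7\eps\|\chi\|+4\eps\qquad(\chi\in X).
\]
Dividing $a$ and $b$ by $1+3\eps$ and letting $\eps\to0$, we conclude that $e\precsim_{\mathrm{loc}}f$.
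\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sim}]
Consider the nest $\G=\{p\oplus\theta(p):p\in\E\}$ in $M_2(\M)$, and the projections $e=1\oplus0$ and $f=0\oplus1$, which commute with it. An invertible $s\in\M$ implements $\theta$ if and only if
\[
\begin{bmatrix}0&0\\s&0\end{bmatrix}\quad\text{and}\quad\begin{bmatrix}0&s^{-1}\\0&0\end{bmatrix}
\]
both leave $\G$ invariant. So conditions (1) and (2) of the theorem are conditions (1) and (2) of Proposition \ref{prop:equiv}.

The projection $r(\G)$ commutes with $e$ and $f$. If $\varphi$ is $\G$-central, so are $\varphi(e\,\cdot\,e)$ and $\varphi(f\,\cdot\,f)$. The $\G$-central functionals supported under $e$ are just the $\E$-central functionals on $\M$, and those supported under $f$ are the $\F$-central ones. Hence $r(\G)=r(\E)\oplus r(\F)$. Finally, the matrix with $w$ in the lower left corner and zeros elsewhere commutes with $\G$ if and only if $wp=\theta(p)w$ for all $p\in\E$. So condition (3) of the theorem is condition (3) of Proposition \ref{prop:equiv}.
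\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:refl}]
Let $\A=\Alg_\M\E$ for a nest $\E$, and let $h\in\M_+^{-1}$. For $p\in\E$, let $\theta(p)\in\M$ be the projection onto $h^{1/2}p\h$. Then $\theta$ is an order isomorphism onto a nest, and $h^{1/2}$ implements it. By Theorem \ref{thm:sim}, it is also implemented by some $s$ with $\|s^{\pm1}\|\le1+\eps$. Then $a=s^{-1}h^{1/2}\in\A^{-1}$ and $h=a^*s^*sa$. Thus $(1+\eps)^{-2}h\le a^*a\le(1+\eps)^2h$, and $\A$ is logmodular.

For the converse we use the theorem of Bhat and Kumar \cite{BK}: if $\A$ is logmodular, then $\mathcal L=\Lat_\M\A$ is commutative, and it is a nest when $\M$ is a factor. This settles the case of factors. In general we combine a computation from \cite{BK} with an argument going back to Gilfeather and Larson \cite{GL}.

Let $p,q\in\mathcal L$ and $e=pq\in\mathcal L$. Take $x\in p^\perp q\M pq^\perp$ with $\|x\|<\frac12$, and choose $a_n\in\A^{-1}$ with $a_n^*a_n\to h=1+x+x^*$ in norm. The elements $ea_ne$ have uniformly bounded inverses in $e\M e$, and
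\[
(ea_ne)^*\,ea_npq^\perp\longrightarrow ehpq^\perp=0 .
\]
So $ea_npq^\perp\to0$. As $qa_n^*=qa_n^*q$ and $a_np=pa_np$, we get
\[
x=p^\perp qhpq^\perp=\lim_np^\perp qa_n^*\,ea_npq^\perp=0 .
\]
Hence $p^\perp q$ and $pq^\perp$ have orthogonal central supports. That is, there is a central projection $z$ with $zp\le zq$ and $z^\perp q\le z^\perp p$.

Let $(q_n)$ be strongly dense in $\mathcal L$, and put $F_0=\{0,1\}$. Obtain the finite nest $F_n\subseteq\mathcal L$ from $F_{n-1}$ by inserting $p'+(p-p')q_n$ between any two consecutive elements $p'<p$. By the previous paragraph, $1$ is a finite sum of central projections $z$ for each of which $zp'\le zq_n\le zp$ for some consecutive pair. For such $z$ we have $zq_n=z\bigl(p'+(p-p')q_n\bigr)$. So every element of $\Alg_\M F_n$ leaves $q_n$ invariant. Therefore $\Alg_\M\mathcal L$ is the algebra of the nest $\bigcup_nF_n$. If $\A$ is $\M$-reflexive, it equals this nest subalgebra.
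\end{proof}

\section{Concluding remarks}

Separability was used in an essential way only in Proposition \ref{prop:riesz} and in the last paragraph of the proof of Corollary \ref{cor:refl}. The other arguments need only a faithful normal state. Thus Theorems \ref{thm:sim} and \ref{thm:SB}, and the logmodularity of nest subalgebras, hold in every $\sigma$-finite von Neumann algebra.

Our construction controls the distance from $s$ to the unitary group, but does not place the error in an ideal. In view of Davidson's theorem, one may ask for more in the semifinite case.

\begin{question}
If $\M$ is a factor of type II$_\infty$, can the element $s$ in Theorem \ref{thm:sim}(2) be chosen to be a unitary plus an element of the norm closed ideal generated by the finite projections?
\end{question}

Theorem \ref{thm:local} characterizes logmodular algebras, but it does not list the non-reflexive ones. A natural test for the criterion is stability under matrix amplification. The Riesz property passes from $\A$ to $M_n(\A)$, so by Theorem \ref{thm:SB} only a question about the strong topology remains.

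\begin{question}
If $\A$ is logmodular in $\M$, is $M_n(\A)$ logmodular in $M_n(\M)$?
\end{question}

\end{document}
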